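# One Scale Suffices: Efficient Approximation Schemes for Highway, Doubling and Minor-Free Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that every subset of aspect ratio $\Delta$ of a metric space embeds, with expected distortion $1+\varepsilon$, into graphs of treewidth $f(\varepsilon,\Delta)$, where $f$ is an arbitrary function. We prove that the dependence on $\Delta$ can then be removed entirely, at the price of buying edges that weigh an $\varepsilon$-fraction of a minimum spanning tree. We also show that the hypothesis holds under all the standard definitions of highway dimension, in doubling metrics, and in minor-free graphs. In all these classes we obtain randomized efficient polynomial-time approximation schemes for subset TSP, Steiner tree, Steiner forest and facility location.

## 1. Introduction

Feldmann, Fung, Könemann and Post [FFKP] embedded graphs of low highway dimension, with expected distortion $1+\varepsilon$, into graphs whose treewidth is polylogarithmic in the aspect ratio (the largest distance divided by the smallest). This gave quasi-polynomial-time approximation schemes (QPTASs) for TSP, Steiner tree and facility location. They asked whether the dependence on the aspect ratio can be removed, so as to obtain polynomial time. They also asked whether their restricted definition of highway dimension is needed.

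We show that neither the aspect ratio nor the choice of definition is an obstacle to approximation schemes. The main theorem applies well beyond highway dimension.

### 1.1 Results

Let $(X,d)$ be a finite metric space, with closed balls $B(x,r)$. A *network* is a graph whose vertices have locations in $X$. The length of an edge is the distance between the locations of its ends. A network *contains* $S\subseteq X$ if it has a designated vertex located at each point of $S$.

**Definition.** $X$ is *$f$-tame* if, for all $\varepsilon>0$ and $\Delta\ge1$, every $S\subseteq X$ of aspect ratio at most $\Delta$ is contained in a random network $H$ of treewidth at most $f(\varepsilon,\Delta)$ with
$$\mathbb E\,d_H(x,y)\le(1+\varepsilon)\,d(x,y)\qquad\text{for all }x,y\in S.$$

An algorithm is *efficient* if it runs in time $C\cdot N^{O(1)}$ on inputs of size $N$, where only $C$ depends on parameters such as $\varepsilon$ and $\Delta$. An EPTAS is an efficient approximation scheme. A class of metrics is *efficiently tame* if one computable $f$ works for the whole class and $H$ can be sampled efficiently.

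For a set $F$ of pairs of points, let $w(F)$ be its total length. Let $d_F$ be the shortest-path pseudometric obtained from $d$ by giving the pairs in $F$ length zero, and let $H_F$ be the network $H$ with its edges measured in $d_F$. Write $\mathrm{St}(S)$ and $\mathrm{St}_{H_F}(S)$ for the minimum cost of a Steiner tree for $S$ in $X$ and in $H_F$.

**Theorem 1.** For every $f$ and $\varepsilon>0$ there is a constant $t$ with the following property. Let $X$ be $f$-tame, and let $T\subseteq X$ have minimum spanning tree weight $W$. Then there is a random pair $(F,H)$, where $H$ is a network containing $T$, such that

1. $H$ has treewidth at most $t$;
2. $\mathbb E\,w(F)\le\varepsilon W$;
3. $\mathbb E\,\mathrm{St}_{H_F}(S)\le(1+\varepsilon)\,\mathrm{St}(S)$ for every $S\subseteq T$.

In an efficiently tame class, $(F,H)$ can be sampled efficiently.

The set $F$ cannot be omitted: grids are tame, but embedding them into constant treewidth requires unbounded expected distortion [CG].

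**Theorem 2.** In every efficiently tame class, subset TSP, Steiner tree, Steiner forest, and uncapacitated facility location with arbitrary opening costs have randomized EPTASs.

Highway dimension $h$ has several definitions. Here are three, each required to hold for every $r>0$.

* **(HD1)** In each ball of radius $cr$, some $h$ vertices hit all shortest paths of length more than $r$ inside the ball. The original definition [AFGW] has $c=4$, whereas [FFKP] needs $c>4$.
* **(HD2)** For each ball of radius $2r$, some $h$ vertices hit all shortest paths of length in $(r,2r]$ that meet the ball [ADFGW].
* **(HD3)** Some set hits all shortest paths of length in $(r,2r]$ and has at most $h$ vertices in each ball of radius $2r$ (used in [DFKK]).

Each implies the next; for the last implication, take a hitting set of minimum size. Feldmann and Filtser [FF] give a further definition based on approximate shortest paths. It includes doubling metrics and (HD1) with $c>4$. We adopt their convention that its hub sets can be computed in polynomial time.

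**Theorem 3.** The following classes are efficiently tame:

* (a) graphs satisfying (HD3) for a fixed $h$;
* (b) graphs of bounded highway dimension in the sense of [FF], including doubling metrics;
* (c) edge-weighted graphs excluding a fixed minor.

### 1.2 Previous work and what is new

The table lists the best previous schemes known to us. A dash means that we know of none, even in quasi-polynomial time. **Theorems 2 and 3 give an EPTAS in every cell.**

| Class | Subset TSP | Steiner tree | Steiner forest | Facility location |
|---|---|---|---|---|
| (HD1) with $c=4$; (HD2); (HD3) | – | – | – | – |
| (HD1) with $c>4$ | EPTAS [FF] | QPTAS [FFKP] | QPTAS via [FFKP] | PTAS [FS] |
| Definition of [FF] | EPTAS [FF] | – | – | – |
| Minor-free graphs | EPTAS [CFKL] | PTAS [Le] | QPTAS [C] | QPTAS [CLPP] |

Disser et al. [DFKK] posed the existence of PTASs under (HD3) as their main question, and solved the case $h=1$ for TSP and Steiner tree.

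Le [Le] recently embedded minor-free graphs into treewidth $O(\varepsilon^{-1}\log n)$, which is optimal. This gives a Steiner tree PTAS whose exponent depends on $\varepsilon$. With known bounded-treewidth algorithms it gives only quasi-polynomial time for Steiner forest and facility location.

Our argument also gives a common proof that these problems have approximation schemes in fixed-dimensional Euclidean, doubling and planar metrics. These cases were previously treated by different methods, for example in [A, M, BGK, CHJ, K, BKM, BHM, CPP].

Our constants are enormous. Unlike [Le], we do not cover problems such as $k$-MST, whose optimum can be much smaller than $W$. We also do not decide whether (HD2) admits an ordinary embedding of polylogarithmic treewidth; Theorem 1 bypasses that question.

### 1.3 The idea

Tameness handles any bounded window of scales. The difficulty is to join unboundedly many windows without paying $\varepsilon W$ for each.

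We show that every metric looks like a line at all places and scales, apart from an exceptional set of total weight $O(W)$. We then build a random hierarchy whose clusters are intervals wherever the metric looks like a line. Two such clusters meet in one place, and joining them costs nothing. At exceptional places we buy the connections. Choosing the window boundaries at random makes this cheap.

Contracting a cheap edge set goes back to Klein [K], and hierarchies with portals to Arora [A] and Talwar [T]. Lemma 8 is in the spirit of Jones's travelling salesman theorem [J] and of potential arguments for light spanners [BLW]. Lemma 6 adapts the "towns" of [FFKP].

## 2. Hub trees and the proof of Theorem 3

A *hub tree* for $Y\subseteq X$ is a rooted tree whose nodes have locations in $X$, with a designated node located at each point of $Y$. Its depth is the largest number of nodes on a path from the root. Every node counts as its own ancestor. The tree *serves* $x,y\in Y$ *with error $a$* if they have a common ancestor $z$ with
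$$d(x,z)+d(z,y)\le d(x,y)+a.$$

We will show that tameness is equivalent to the following property.

> **(H)** For every $\delta\in(0,1)$ there is $k(\delta)$ such that every $Y\subseteq X$ of diameter at most $D$ has a random hub tree of depth at most $k(\delta)$ that serves each pair with error $\delta D$ with probability at least $1-\delta$.

**Lemma 4.** Graphs with nonnegative edge lengths that exclude a fixed minor satisfy (H).

*Proof.* We use two known results for such graphs, both with polynomial-time algorithms.

* For each $R>0$ there is a random partition into connected sets of diameter at most $R$, measured in the whole graph, that cuts an edge of length $\ell$ with probability at most $\beta\ell/R$. Here $\beta$ depends only on the minor [KPR].
* For each $a\ge2$ the vertices split into $a$ classes such that deleting any one class leaves treewidth bounded in terms of $a$ and the minor [D+, DHK].

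An *elimination forest* of a graph is a rooted forest on its vertices in which the ends of every graph edge are ancestor and descendant. Following Dvořák and Sereni [DS], we first show that from a graph of treewidth $w$ one can delete a random set, containing each vertex with probability at most $w/a$, so that the rest has an elimination forest of depth at most $a^w$.

The case $w=0$ is trivial. Otherwise complete the graph to a connected chordal graph of treewidth $w$ and take its breadth-first layers. By standard properties of chordal graphs, each layer has treewidth at most $w-1$, and the neighbours that a connected subset of a layer has in the previous layer form a clique. Delete the layers in a random residue class modulo $a$, and apply induction in the other layers, using one tree for each remaining component of a layer. Hang each such tree below its deepest surviving neighbour in the previous layer, if it has one. This gives the required forest.

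Together with the second cited result, this shows that a minor-free graph has an elimination forest of bounded depth after a random deletion with arbitrarily small constant probability per vertex.

Now take the random partition with $R=\delta D/2$. With probability at least $1-\delta/2$, a fixed shortest path between $x,y\in Y$ meets at most $m=1+4\beta/\delta^2$ parts. Contract the parts, and delete each with probability at most $\delta/(2m)$ to obtain an elimination forest of bounded depth. Locate each part at one of its points and add a common root. Attach each point of $Y$ below its part, or below the root if its part was deleted.

With probability at least $1-\delta$, no part meeting the path is deleted. These parts form a connected set, so one of them is an ancestor of all of them. It is located within $\delta D/2$ of the path, so it serves $x,y$ with error $\delta D$. ∎

**Lemma 5.** Tameness and (H) are equivalent, with $f$ and $k$ bounded in terms of each other. Both implications preserve efficient sampling.

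*Proof.* Assume (H), and let $S$ have minimum distance $1$ and diameter at most $\Delta$. Sample a hub tree with $\delta=\varepsilon/(3\Delta)$, add a new root located in $S$, and join every node to all its ancestors. The treewidth is at most $k(\delta)$. The expected additive error is at most $\delta\Delta+\delta\cdot2\Delta=\varepsilon$.

Conversely, assume tameness. Let $S$ be a maximal subset of $Y$ with pairwise distances above $\delta D/8$. Embed $S$ into a network $H$ with $\varepsilon=\delta^2/8$. By Markov's inequality, each pair of $S$ has additive error at most $\delta D/4$ with probability at least $1-\delta/2$.

Add a vertex located in $S$ and adjacent to all of $S$, so that $S$ has diameter at most $2D$ in $H$. Since $H$ has bounded treewidth, Lemma 4 applies to it, and its second cited result is not needed. Applying the lemma with parameter $\delta/8$ adds error $\delta D/4$ and failure probability $\delta/8$. Finally, attach each point of $Y$ below its nearest point of $S$. This adds error at most $\delta D/2$. ∎

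**Lemma 6.** Suppose that for all $\eta\in(0,1)$ and $r>0$ there is a set $Q_{\eta,r}\subseteq X$ such that

* each ball of radius $2r$ contains at most $h(\eta)$ points of $Q_{\eta,r}$;
* whenever $r<d(x,y)\le2r$, some $z\in Q_{\eta,r}$ satisfies $d(x,z)+d(z,y)\le(1+\eta)d(x,y)$.

Then $X$ satisfies (H), with $k$ depending only on the function $h$.

*Proof.* Scale so that $D=1$, and put $\eta=\delta/300$. Call $z$ a *hub* for $x,y$ if $d(x,z)+d(z,y)\le d(x,y)+\eta$.

For nonempty $A\subseteq X$, obtain $A^+$ by adding to $A$ all points of $Q_{\eta,r}$ within $2r$ of $A$, for every power $r$ of $1.1$ in $[\eta/2,1]$. Then $|A^+|/|A|$ is bounded. Moreover,

> $(*)$ $A^+$ contains a hub for each pair $x,y\in Y$ with $d(x,y)\ge\eta$ and $d(x,A)+d(y,A)\le2.5\,d(x,y)$.

Indeed, choose $r$ with $r<d(x,y)\le1.1r$, and take $z\in Q_{\eta,r}$ as in the hypothesis. Averaging the routes from $z$ to $A$ through $x$ and through $y$ gives $d(z,A)\le\frac12(3.5+\eta)d(x,y)\le2r$.

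We build the tree recursively. A call receives a set $Y'\subseteq Y$, the set $A$ of locations on the current path from the root, and a bound $R\le1$ on the distance from each point of $Y'$ to $A$. Initially $Y'=Y$, the set $A$ is one point of $Y$, and $R=1$.

Let $A_0=A$ and $A_{j+1}=A_j^+$. Choose $j$ uniformly from $\{0,\dots,m-1\}$, where $m$ is a large constant. Extend the current path to include all of $A_{j+1}$, and write $\rho(x)=d(x,A_j)$. Call $x\in Y'$ *unstable* if $d(x,A_{j+1})<\rho(x)-\eta$. For a given $x$ this happens for at most $1/\eta$ values of $j$.

Attach the unstable points, and the points with $\rho(x)\le\delta/2$, as leaves at the end of the path. On the remaining points of $Y'$, define a graph by
$$x\sim y\iff d(x,y)<0.4\,(\rho(x)+\rho(y)).$$
By $(*)$, distinct nonadjacent points have a hub in $A_{j+1}$. As they are stable,
$$d(x,y)\ge\rho(x)+\rho(y)-3\eta\ge0.99\,(\rho(x)+\rho(y)).$$
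If they have a common neighbour $u$, then also $d(x,y)<0.4(\rho(x)+\rho(y))+0.8\rho(u)$. Hence
$$\min\{\rho(x),\rho(y)\}<0.8\,\rho(u).\tag{1}$$

Consider a shortest path in this graph between two points with $\rho\ge0.8R$. If it had interior vertices, apply (1) at an interior vertex $u$ of least $\rho$. This gives a neighbour on the path with $\rho<0.8\rho(u)\le0.8R$, which can be neither interior nor an end.

So in each component, the points with $\rho\ge0.8R$ are pairwise adjacent, and hence within $0.8R$ of each other. Start a separate branch for each component, put one such point on it if one exists, and recurse on the component with bound $0.8R$.

Once $R\le\delta/2$, all points become leaves. Thus there are $s=O(\log(2/\delta))$ rounds, and the depth is bounded.

For a pair $x,y$, consider the last call that contains both, and suppose neither is unstable. Then either one of them has $\rho\le\delta/2$, or they lie in different components. In both cases they are served with error $\delta$. The failure probability is at most $2s/(\eta m)$, which is at most $\delta$ for large $m$. ∎

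*Proof of Theorem 3.* Part (c) follows from Lemmas 4 and 5. For (b), Feldmann and Filtser [FF] construct in polynomial time sets that cover the distances in $(r,(2+\eta)r]$ in the sense of Lemma 6 and have at most $h(\eta)$ points in each ball of radius $(2+4\eta)r$. In doubling metrics, $\eta r/2$-nets suffice.

For (a), the sets of (HD3) satisfy Lemma 6. We need not compute them, since the proof uses only a set $A^+\supseteq A$ of bounded size with property $(*)$. Break ties between shortest paths consistently. The shortest paths of the pairs in $(*)$ have a hitting set of some bounded size $s$, by the argument for $(*)$. They form a set system of VC-dimension at most $2$, so a hitting set of size $O(s\log (2s))$ can be found in polynomial time [ADFGW]. ∎

## 3. Tame metrics have random partitions

**Lemma 7.** Let $X$ be $f$-tame. For every $\omega>0$ there is $\kappa(\omega)\ge1$, depending only on $f$ and $\omega$, with the following property. For every $r>0$, $X$ has a random partition into sets of diameter at most $\kappa(\omega)r$ that separates each pair at distance at most $r$ with probability at most $\omega$. It can be sampled efficiently.

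*Proof.* We begin with a weak partition of a set $U$ of diameter at most $D$. Sample a hub tree with $\delta=1/20$ and depth at most $k$. Each point independently chooses a uniformly random ancestor among those located within $D/10$ of it, and points with the same choice form a part. Parts have diameter at most $D/5$. A pair at distance at most $D/20$ lies in one part with probability at least $p=1/(2k^2)$.

We amplify this by a spectral argument. Let $r=1$, and put arbitrary nonnegative weights on the pairs at distance at most $1$. Let $M$ be the symmetrically normalized adjacency matrix of this weighted graph, ignoring isolated vertices. Let $\theta(U)$ be the largest eigenvalue of the principal submatrix $M_U$. The whole vertex set has $\theta=1$.

Suppose that $U$ has diameter at most $20t$, for a positive integer $t$. Let $\psi\ge0$ be a unit eigenvector for $\theta(U)$. Then
$$\theta(U)^t=\sum_{x,y}\psi_x\,(M_U^t)_{xy}\,\psi_y .$$
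All terms are nonnegative, and they vanish unless $d(x,y)\le t$. So in some outcome of the weak partition, the pairs inside parts contribute at least a $p$-fraction of the sum. Hence for some part $P$, the restriction $\psi_P$ is nonzero and
$$\psi_P^{\mathsf T}M_U^t\,\psi_P\ge p\,\theta(U)^t\,\|\psi_P\|^2.$$
All walks counted on the left stay in the set $U'$ of points of $U$ within distance $t$ of $P$. Thus $U'$ has diameter at most $6t\le10t$, and $\theta(U')\ge p^{1/t}\theta(U)$.

Starting from the whole vertex set, apply this for $t=2^jt_0,\,2^{j-1}t_0,\dots,t_0$, with $j$ large. We obtain a set of diameter at most $10t_0$ with $\theta\ge p^{2/t_0}$. A ball of radius $10t_0$ containing it satisfies the same bound.

By Cheeger's inequality for Dirichlet eigenvalues, this ball contains a nonempty set whose boundary weight is at most $\sqrt{2(1-\theta)}$ times its total degree. For a large constant $t_0$ this factor is below $\omega/4$. Such a set is found by trying all balls and sweeping their eigenvectors.

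Remove the set with its edges and repeat, making isolated vertices singletons. The resulting partition has diameter at most $20t_0$ and cuts at most an $\omega/2$ fraction of the weight. As the weights were arbitrary, the minimax theorem gives the random partition. The multiplicative weights method computes it, with $\omega$ in place of $\omega/2$. ∎

## 4. Every metric is straight at most places and scales

In this section $T$ is any finite metric space, with minimum spanning tree weight $W$. Let $K\ge2$ and $r_l=K^l$. Let $N_l\subseteq T$ have pairwise distances greater than $r_l$.

A set $Y\subseteq N_l$ is *straight* (at level $l$) if some $g:Y\to\mathbb R$ satisfies
$$\bigl|\,d(x,y)-|g(x)-g(y)|\,\bigr|\le r_l/10\qquad\text{for all }x,y\in Y.$$
The values of $g$ then differ by more than $0.9r_l$. Let $A_l(b)$ be the set of $x\in N_l$ for which $N_l\cap B(x,br_l)$ is not straight.

**Lemma 8.** For every $b\ge1$ there is a constant $C_b$ with $\sum_l r_l\,|A_l(b)|\le C_bW$.

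*Proof.* Place $T$ isometrically in $\ell_\infty^{|T|}$. In this proof, balls are taken in that space. A *$\rho$-frame* is a connected finite union $\Gamma$ of segments (or a point) that comes within $\rho$ of every point of $T$. Write $|\Gamma|$ for its length, and $\Psi(\rho)$ for the infimum of these lengths. The function $\Psi$ is nonincreasing, with values in $[0,W]$.

**Claim.** Let $\Gamma$ be a $\rho$-frame, let $Z\subseteq T$ and $s>\rho$, and let $U$ be the union of the open balls of radius $s$ around $Z$. Then
$$|\Gamma\cap U|\le|\Gamma|-\Psi(\rho+s)+2s|Z|.\tag{2}$$

We may assume $Z\ne\emptyset$. The components of $\Gamma\setminus U$ and the closed balls around $Z$ have a connected intersection graph. Take a spanning tree of it, rooted at a ball. Replace each ball by its centre and each tree edge by a segment. The segment has length $s$ between a centre and a component, and at most $2s$ between two centres.

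Every component that is not a leaf has a centre as a child. So all segments except those leading to leaf components can be charged to the centres, at most $2s$ to each.

For each leaf component, trim length $s$ from the union of the component and its segment, keeping the rest connected to the centre. This pays for the segment, and each trimmed point is within $s$ of what remains. The result is a $(\rho+s)$-frame of length at most $|\Gamma\setminus U|+2s|Z|$, which proves (2).

Now fix $l$ with $A=A_l(b)\neq\emptyset$. Put $r=r_l$, $\rho=r/100$ and $R=br$. Choose a $\rho$-frame $\Gamma$ with $|\Gamma|\le\Psi(\rho)+r$, and let $D_l=|\Gamma|-\Psi(30R)$. Let $Z$ be a maximal subset of $A$ with pairwise distances above $20R$. We show that
$$|Z|\le1+101D_l/r.\tag{3}$$

Assume $|Z|\ge2$. Let $Z_1$ consist of those $z\in Z$ whose open ball of radius $10R$ contains length at least $21R$ of $\Gamma$. These balls are disjoint, so (2) gives $R|Z_1|\le D_l$.

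Let $z\in Z\setminus Z_1$. Some sphere around $z$ of radius $u\in(2R,10R)$ meets $\Gamma$ in at most two points, since otherwise the ball of radius $10R$ would contain length at least $24R$. Put $\Gamma_z=\Gamma\cap B(z,u)$. As $\Gamma$ is connected and leaves this ball, every component of $\Gamma_z$ meets the sphere. We shorten $\Gamma$ by at least $\rho$ as follows.

* If no component of $\Gamma_z$ contains two points of the sphere, delete the part of $\Gamma$ in the open ball. This saves at least $u-\rho\ge\rho$.
* Otherwise $\Gamma_z$ is connected and meets the sphere in exactly two points $p,q$. Replace it by the segment $pq$.

Suppose that the second operation saved less than $\rho$. Take an arc from $p$ to $q$ in $\Gamma_z$. Arc length along it agrees with distance up to error $\rho$, and all of $\Gamma_z$ is within $\rho$ of it. So each point of $N_l\cap B(z,R)$ is within $2\rho$ of the arc. Mapping these points to the arc-length parameters of their nearest points distorts distances by at most $5\rho<r/10$. This contradicts $z\in A$.

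The operations take place in disjoint balls and preserve connectivity. Together they produce a $30R$-frame, so $\rho|Z\setminus Z_1|\le D_l$. This proves (3).

The balls of radius $r/2$ around the points of $A$ are disjoint and lie at distance less than $21R$ from $Z$. Each contains length at least $r/4$ of $\Gamma$, because $|N_l|\ge2$. By (2) and (3),
$$r|A|/4\le D_l+42R|Z|=O(b)\,(D_l+r).$$
We sum over the levels with $A_l(b)\ne\emptyset$. These have $r_l<W$, so their $r_l$ sum to at most $2W$. Finally, $\sum_l\bigl(\Psi(r_l/100)-\Psi(30br_l)\bigr)=O(W\log 2b)$ by telescoping. ∎

## 5. Proof of Theorem 1

Fix the constants
$$\lambda=5\kappa(1/2),\qquad K=\lambda\max\{10^4,\kappa(1/20)\},\qquad \nu=\lceil\log_2(2K^2)\rceil .$$
In this section $O(\cdot)$ hides factors that depend only on $f$. A large integer $L$ and a small $\delta\in(0,1)$ are chosen at the end.

Assume $|T|\ge2$, and scale so that all distances in $T$ exceed $2r_L$, where $r_l=K^l$. Let $N_0=T$, and let $N_{l+1}$ be a maximal subset of $N_l$ with pairwise distances above $r_{l+1}$.

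The points of $N_l$ are the *nodes of level $l$*. The same point gives different nodes on different levels. A node of level $l$ is *rough* if it lies in $A_l(10)$, and *smooth* otherwise. All random choices below use fresh randomness.

### 5.1 Parents

We define a random map $\varphi_l:N_l\to N_{l+1}$. Write $R=r_{l+1}$.

As in the random-shift method [MPX], give each $y\in N_{l+1}$ an independent uniform shift $\xi_y\in[0,R/2]$. For $x\in N_l$, let $v(x)$ be the $y$ that minimizes $d(x,y)+\xi_y$. Then $d(x,v(x))\le1.5R$, and $v(y)=y$ for $y\in N_{l+1}$.

Also partition $N_l$ by Lemma 7 with $r=\lambda r_l$ and $\omega=1/20$. The parts have diameter at most $R$. Assign to each part a node of $N_{l+1}$ within $R$ of one of its points.

If $v(x)$ is smooth, set $\varphi_l(x)=v(x)$. Otherwise let $\varphi_l(x)$ be the node assigned to the part of $x$. In both cases $d(x,\varphi_l(x))\le2R$.

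For a node $x$ of level $l\le j$, write $x_j$ for its ancestor of level $j$ under these maps. Then
$$d(x,x_j)\le2.1\,r_j .$$
We regard a point $u\in T$ as a node of level $0$. By our scaling, $u_l=u$ for $l\le L$.

**Lemma 9.** If $x,x'\in N_l$ and $d(x,x')\le\lambda r_l$, then $\Pr[\varphi_l(x)\ne\varphi_l(x')]\le1/10$.

*Proof.* If the images differ, then either the partition separates $x,x'$, or $v(x)\ne v(x')$ and one of these two nodes is smooth. The first event has probability at most $1/20$.

If the second event is possible, then all candidates for $v(x)$ and $v(x')$ lie within $4R$ of a smooth node of level $l+1$, so there are at most $10$ of them. The event $v(x)=y\ne y'=v(x')$ confines $\xi_y-\xi_{y'}$ to an interval of length at most $2\lambda r_l$, so it has probability at most $4\lambda/K$. The sum over the ordered pairs $y,y'$ is at most $360\lambda/K\le1/20$. ∎

### 5.2 Contacts

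On each level $l$ we define a graph on $N_l$, whose edges we call *contacts*. Two distinct nodes are *close* if their distance is at most $5r_l$. Most close pairs will be given a *route*, which is a short path of contacts.

A node $z\in N_l$ is *between* $x$ and $y$ if $\max\{d(x,z),d(z,y)\}<d(x,y)$. In a straight set this holds exactly when $g(z)$ lies strictly between $g(x)$ and $g(y)$.

**Plain contacts.** Let $x,y$ be close, with $x$ smooth. The nodes between them lie in the straight set $N_l\cap B(x,10r_l)$. Listing them in order gives a path from $x$ to $y$ with at most five edges. This path is the route of the pair, and its edges are *plain* contacts.

No node is between the ends of a plain contact, since such a node would lie in the same straight set. Similarly, all plain contacts at a node of this route join consecutive nodes of that set. So every node has at most two plain contacts.

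**Star contacts.** Sample $\nu$ independent partitions of the rough nodes, using Lemma 7 with $r=5r_l$ and $\omega=1/2$. In each part of each partition, join one node to all the others. A close pair of rough nodes that shares a part is given a route of at most two edges in one such star. Thus each close pair has a route with probability at least $1-2^{-\nu}$.

**Inherited contacts and successors.** Let $e=xy$ be a contact of level $l-1$. If $x_l=y_l$, then $e$ has no successors. Otherwise $x_l,y_l$ are close, since $d(x_l,y_l)\le4r_l+\lambda r_{l-1}$. If this pair has a route, the edges of the route are the *successors* of $e$. If not, we add $x_ly_l$ as an *inherited* contact, and it is the only successor of $e$.

Every contact of level $l$ has length at most $\lambda r_l$. Star and inherited contacts have two rough ends. We call the maps $\varphi_l$, together with the contacts and routes, the *hierarchy*.

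The *heirs* of a contact $e$ are $e$ itself, its successors, their successors, and so on. We say that $e$ *reaches* level $j$ if it has an heir on level $j$. A contact $e=xy$ of level $l$ has the following properties for $j\ge l$.

* **(C1)** Given the hierarchy up to level $l$, it reaches level $j$ with probability at most $2^{l-j}$. Indeed, by Lemma 9 each contact has at most $5/10$ successors in expectation.
* **(C2)** Its heirs of level $j$ contain a walk from $x_j$ to $y_j$. In particular, it reaches level $j$ if $x_j\ne y_j$.
* **(C3)** The ends of its heirs of level $j$ are within $2\lambda r_j$ of $x$. Indeed, passing to a successor on level $i$ moves the ends by at most $(\lambda+2)r_i$.

A contact of level $l$ is *regular* if one of its ends lies outside $A_l(30K)$, and *irregular* otherwise. Regular contacts are plain. The next lemma says that they neither branch nor merge.

**Lemma 10.** Let $e=xy$ be a regular contact of level $l$ that has a successor. Then its only successor is $e'=x_{l+1}y_{l+1}$, both ends of $e'$ are smooth, and $e$ is the only predecessor of $e'$.

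*Proof.* Put $r=r_l$ and $R=r_{l+1}$. Say that $Y=N_l\cap B(x,30R)$ is straight, and order it by $g$. All nodes of levels $l$ and $l+1$ within $20R$ of $x$ are smooth. Hence $\varphi_l=v$ within $9R$ of $x$.

We claim that $v$ is nondecreasing on $N_l\cap B(x,20R)$. For $c<c'$ in $N_{l+1}\cap Y$, consider the function
$$z\mapsto d(z,c)+\xi_c-d(z,c')-\xi_{c'}$$
on $Y$. For $z\le c$ it is at most $-R/2+0.3r<0$, and likewise it is positive for $z\ge c'$. Between $c$ and $c'$ it increases by at least $1.8r-0.4r>0$ at each step. So $z<z'$, $v(z)=c'$ and $v(z')=c$ cannot all hold, which proves the claim.

Let $ab$ be a contact of level $l$ with both ends within $9R$ of $x$ and with $v(a)\ne v(b)$. It is plain, so $a$ and $b$ are consecutive in $Y$. Since $v$ is nondecreasing and fixes $N_{l+1}$, no node of level $l+1$ is between $v(a)$ and $v(b)$. Thus $v(a)v(b)$ is the only successor of $ab$. By monotonicity, different such contacts have different successors. This applies in particular to $e$.

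Finally, let $ab$ be any predecessor of $e'$. As $e'$ has smooth ends, it lies on a plain route from $a_{l+1}$ to $b_{l+1}$. So $a$ and $b$ are within $2R+5R+2R=9R$ of $x$. By the previous paragraph, $ab=e$. ∎

Let $I_l$ be the number of irregular contacts of level $l$. At most $(1+\nu)|A_l(30K)|$ of them are plain or star contacts. By Lemma 10, only irregular contacts produce inherited contacts, and each does so with probability at most $2^{-\nu}$. Therefore
$$\mathbb E I_l\le(1+\nu)|A_l(30K)|+2^{-\nu}\,\mathbb E I_{l-1}.$$
Since $2^{-\nu}K\le1/2$, Lemma 8 gives
$$\mathbb E\sum_l r_lI_l=O(W).\tag{4}$$

Each contact $e$ has an *anchor* $\alpha(e)\in T$. If $e$ has a regular predecessor, which is then unique, it takes that predecessor's anchor. Otherwise $\alpha(e)$ is one of the ends of $e$.

By Lemma 10, the anchor of a contact of level $j$ is within $2.1r_j$ of one of its ends. So in (C3), the anchors of the heirs of level $j$ are within $3\lambda r_j$ of $x$.

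### 5.3 Bought edges and portals

Choose $\sigma$ uniformly from $\{0,\dots,L-1\}$, independently of the hierarchy. The *cut levels* are $\sigma,\sigma+L,\sigma+2L,\dots$, up to the first one with $r_j\ge2W$. This top level has one node and no contacts. We buy two sets of edges.

* $F_1$: for each irregular contact $e$ that reaches a cut level above its own level, join $\alpha(e)$ to the anchors of the successors of $e$.
* $F_2$: for each cut level $j$, form the graph on the anchors of the irregular contacts of level $j$ in which points at distance at most $16\lambda r_j$ are adjacent. Take a spanning forest of it.

An irregular contact of level $l$ is charged $O(r_l)$, and only if it reaches a cut level $j\ge l$. By (C1) this has probability at most $\sum_{s\ge0}2^{-s}/L$. By (4),
$$\mathbb E\,w(F_1\cup F_2)=O(W/L).\tag{5}$$

Call two points *equivalent* if they are equal or connected by $F_1\cup F_2$. Following a chain of successors gives one more property.

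* **(C4)** If $e$ reaches a cut level $j$, then $\alpha(e)$ is equivalent to the anchor of an heir of $e$ of level $j$.

Indeed, along the chain a regular contact passes on its anchor, and an irregular contact contributes an edge of $F_1$.

For a cut level $j$ and $z\in X$, consider the anchors of level-$j$ contacts that lie in $B(z,8\lambda r_j)$. The *portal set* $P_j(z)$ contains one of these anchors from each equivalence class that they meet.

We have $|P_j(z)|=O(1)$. The anchors of irregular contacts in this ball are all equivalent, by $F_2$. If the ball contains the anchor of a regular contact, let $x$ be an end of that contact outside $A_j(30K)$. Every contact with its anchor in the ball has both ends within $20\lambda r_j$ of $x$. By straightness there are only $O(\lambda)$ such nodes.

### 5.4 The network

We first build a network called the *skeleton*. It has a vertex for each node of each cut level. The nodes of level $\sigma$ are the designated vertices for $T$.

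Let $j$ and $j+L$ be cut levels, and let $c\in N_{j+L}$. The *children* of $c$ are the nodes $x\in N_j$ with $x_{j+L}=c$. We add the following piece to the skeleton.

1. Extend the children to a maximal subset $S_c$ of $B(c,3r_{j+L})\subseteq X$ with pairwise distances above $r_j$. Its aspect ratio is at most $6K^L$.
2. By tameness, sample a network $G_c$ containing $S_c$, with expected distortion $1+\delta$. Identify the children with their designated vertices. All vertices of $G_c$ are said to have level $j$.
3. If $c$ has at most $20K^L$ children, add to $G_c$ all edges between them.
4. Join the node $c$ to each of its children.

The pieces are glued at single vertices in a tree pattern. So the skeleton has treewidth at most $f(\delta,6K^L)+20K^L+1$.

A contact $xy$ between two children of $c$ is *broken* if $d_{G_c}(x,y)>2d(x,y)$. We buy a third set of edges.

* $F_3$: for each broken contact $xy$ of level $j$, join $c$ to every point of $P_j(x)$.

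Given the hierarchy and $\sigma$, each contact is broken with probability at most $\delta$, by Markov's inequality. It can be broken only if $c$ has more than $20K^L$ children. In that case all the children lie in $A_j(5K^L)$, because a straight set of radius $5K^Lr_j$ has at most $20K^L$ points.

So at most $I_j+|A_j(5K^L)|$ contacts of level $j$ can be broken, and each costs $O(r_{j+L})$. By (4) and Lemma 8,
$$\mathbb E\,w(F_3)\le\delta\,C(L)\,W,\tag{6}$$
where $C(L)$ does not depend on $\delta$. Let $F=F_1\cup F_2\cup F_3$.

To obtain $H$, replace each skeleton vertex $z$ of level $j$ by its *fibre*, which consists of $z$ and a new vertex at each point of $P_j(z)$. Join two vertices if they lie in the same fibre or in the fibres of adjacent skeleton vertices. Fibres have size $O(1)$, so the treewidth of $H$ is bounded in terms of $f$, $L$ and $\delta$.

### 5.5 Distances

**Lemma 11.** Let $e=xy$ be a contact that reaches a cut level $j$. Then $H_F$ has a path from the fibre of $x_j$ to the fibre of $y_j$ all of whose vertices are at $d_F$-distance zero from $\alpha(e)$.

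*Proof.* Call a skeleton vertex *usable* if its fibre contains a vertex at $d_F$-distance zero from $\alpha(e)$. It suffices to connect $x_j$ to $y_j$ through usable vertices of the skeleton.

Suppose that $e$ reaches a cut level $i$. By (C4), $\alpha(e)$ is equivalent to the anchor of a level-$i$ contact, and this anchor is within $3\lambda r_i$ of $x$. So every skeleton vertex of level $i$ within $5\lambda r_i$ of $x$ is usable.

Now let $i$ be the highest cut level that $e$ reaches. The ancestors of $x$ and $y$ on the cut levels from $j$ to $i$ are usable, so it remains to connect $x_i$ to $y_i$. Follow the walk of heirs given by (C2).

An edge $ab$ of this walk has both ends within $2\lambda r_i$ of $x$, so they are usable. It does not reach level $i+L$, so $a$ and $b$ are children of the same node $c$.

If $ab$ is not broken, $G_c$ has a path from $a$ to $b$ of length at most $2\lambda r_i$. All its vertices are within $4\lambda r_i$ of $x$, so they are usable. If $ab$ is broken, then $F_3$ makes $c$ usable, and we take the path $a,c,b$. ∎

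**Lemma 12.** Let $u,u'\in T$ be distinct, and let $i$ be a level, at most the top level, with $d(u,u')\le r_i/2$. There is a random variable $Z$, determined by the hierarchy, such that
$$\mathbb E Z^2=O(r_i^2)\qquad\text{and}\qquad \mathbb E\bigl[d_{H_F}(u,u')\mid\text{hierarchy},\sigma\bigr]\le Z .$$

*Proof.* On every level from $i$ upwards, the ancestors of $u$ and $u'$ are equal or close. Let $l\ge i$ be the first level on which they are equal or have a route. Then $\Pr[l\ge i+s]\le2^{-\nu s}\le(2K^2)^{-s}$, so $\mathbb E\,r_l^2\le2r_i^2$. We show that $Z=O(r_l)$ works.

Let $j$ be the first cut level with $j\ge l$. Since $i>L$, the level $j-L$ is also a cut level, and $j-L<l$. Climbing the skeleton from $u$ to $u_{j-L}$ and from $u'$ to $u'_{j-L}$ costs $O(r_l)$.

If $u_j=u'_j=c$, then $G_c$ joins $u_{j-L}$ to $u'_{j-L}$ at expected cost $O(r_l)$.

Otherwise consider the route from $u_l$ to $u'_l$. Apply Lemma 11 to those of its contacts whose ends have different ancestors on level $j$. This gives at most five paths of length zero, each at $d_F$-distance $O(r_l)$ from $u$. The first starts in the fibre of $u_j$, each later one starts in the fibre where the previous one ends, and the last ends in the fibre of $u'_j$. So at most six edges of $H_F$, each of length $O(r_l)$, join them into a walk from $u_{j-L}$ to $u'_{j-L}$. ∎

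### 5.6 Steiner trees

By the theorem of Borchers and Du [BD], there is $q=q(\varepsilon)$ with the following property. Every set $S$ is spanned by a connected hypergraph whose hyperedges $S'\subseteq S$ have size at most $q$ and satisfy $\sum\mathrm{St}(S')\le(1+\varepsilon/3)\,\mathrm{St}(S)$. We may assume $\varepsilon\le1$. It therefore suffices to prove part 3 of Theorem 1, with factor $1+\varepsilon/3$, when $2\le|S|\le q$.

Let $\tau=\mathrm{St}(S)\le W$. Let $i$ be the least level with $\tau\le r_i/2$, so that $r_i=O(\tau)$. Let $j$ be the first cut level with $j\ge i$. Then $j-i$ is uniform on $\{0,\dots,L-1\}$.

Put $s=\lceil\sqrt L\rceil$. Call the outcome *good* if $j-L\le i-s$ and all points of $S$ have the same ancestor $c$ on level $j$. This event is determined by the hierarchy and $\sigma$. By Lemma 9, two given points of $S$ have different ancestors on level $j$ with probability at most $\mathbb E\,10^{i-j}\le2/L$. Hence
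$$\Pr[\text{not good}]\le(s+2q)/L.$$

Suppose the outcome is good. Some optimal Steiner tree for $S$ has fewer than $2q$ edges, and it lies in $B(c,3r_j)$. Move each $u\in S$ to $u_{j-L}$, and each Steiner point to its nearest point of $S_c$. Every point moves by $O(r_{j-L})$. Replace the tree edges by shortest paths in $G_c$, and connect each $u$ to $u_{j-L}$ in the skeleton. The conditional expected cost is at most
$$(1+\delta)\tau+O(q\,r_{j-L})\le\bigl(1+\delta+O(qK^{-s})\bigr)\tau .$$

If the outcome is not good, connect one point of $S$ to all the others by shortest paths in $H_F$. By Lemma 12 and the Cauchy–Schwarz inequality, this case contributes at most
$$O\Bigl(q\sqrt{(s+2q)/L}\Bigr)\,\tau$$
to the expectation.

Choose $L$ so large that these two error terms total at most $\varepsilon\tau/6$ and (5) is at most $\varepsilon W/2$. Then choose $\delta\le\varepsilon/6$ so small that (6) is at most $\varepsilon W/2$. All three parts of Theorem 1 follow.

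The number of levels is $O(L)$ plus a polynomial in the input size. In an efficiently tame class, every step is efficient. ∎

## 6. Proof of Theorem 2

For each problem we compute a feasible solution of expected cost $(1+O(\varepsilon))\mathrm{OPT}$. Markov's inequality, applied to the excess over $\mathrm{OPT}$, and repetition then give the guarantee with high probability.

### 6.1 Network design

An edge of $H_F$ of length $a$ corresponds to a walk in $X$ whose edges outside $F$ have total length $a$. So a subgraph of $H_F$ lifts to $X$, keeping all its connections, at extra cost at most $w(F)$.

A closed walk lifts at extra cost at most $2w(F)$. Indeed, while an edge of $F$ is used three or more times, delete two copies of it. The multigraph stays connected and Eulerian.

**Subset TSP and Steiner tree.** Apply Theorem 1 to the terminal set, for which $W\le2\,\mathrm{OPT}$. By part 3, the expected optimum in $H_F$ is at most $(1+\varepsilon)\mathrm{OPT}$. For TSP, apply part 3 to each pair of consecutive terminals of an optimal tour. Solve the problem exactly in $H_F$ by the standard dynamic program for bounded treewidth, and lift the solution.

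**Steiner forest.** Bateni, Hajiaghayi and Marx [BHM] show that in any graph one can, in polynomial time, partition the demands into groups and find a tree spanning each group's terminals, such that

* the trees have total cost at most $(4/\varepsilon+2)\mathrm{OPT}$;
* the optima of the groups sum to at most $(1+\varepsilon)\mathrm{OPT}$.

Apply Theorem 1, with accuracy $\varepsilon^2$, to the terminals of each group. The sets $F$ have total expected cost $O(\varepsilon)\mathrm{OPT}$. By part 3, applied to each tree of an optimal forest, each group's optimum grows by a factor of at most $1+\varepsilon^2$ in expectation.

Feldmann and Lampis [FL] give a $(1+\varepsilon)$-approximation for Steiner forest on graphs of treewidth $t$, in time $2^{O((t^2/\varepsilon)\log(t/\varepsilon))}N^{O(1)}$. Run it in each $H_F$, and take the union of the lifted solutions.

### 6.2 Facility location

Here $W$ can be much larger than $\mathrm{OPT}$, so we use (H) and Lemma 7 directly. Let facility $i$ have opening cost $o_i$, and let $j$ range over the clients. Following Mettu and Plaxton [MP], let $s_i\ge0$ be least with
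$$\sum_j\max\{0,\,s_i-d(i,j)\}=o_i .$$
Define the $1$-Lipschitz function $p(x)=\min_i\,(d(x,i)+2s_i)$.

If the optimum serves a client set $C$ from $i$, then $|C|s_i\le o_i+\sum_{j\in C}d(i,j)$. Summing over the open facilities gives
$$\sum_jp(j)\le3\,\mathrm{OPT}.\tag{7}$$

**Penalties.** Allow each client $j$ to pay $p(j)$ instead of connecting. Any set $O$ of open facilities can be extended to an ordinary solution whose cost is at most the cost of $O$ with penalties.

To do so, while some facility $i$ has $d(i,O)>2s_i$, open such a facility with least $s_i$. Just before it is opened, consider a client $j$ with $d(i,j)<s_i$. Then $d(j,O)>s_i$. Also $p(j)\ge s_i$: the facility $i'$ attaining $p(j)$ either has $s_{i'}\ge s_i$, or has $d(i',O)\le2s_{i'}$, in which case $p(j)\ge d(j,O)$.

So $j$ saves at least $s_i-d(i,j)$, and these savings pay for $o_i$. When the process stops, $d(j,O)\le p(j)$ for every client, and no penalty is needed.

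**Splitting the instance.** Assume $\varepsilon\le1/2$. Ignore the clients and facilities with $p=0$; these clients pay penalty zero. Put $\Lambda=\varepsilon^{-1/\varepsilon}$.

1. Group the points by the value of $p$ into windows $[a,\Lambda a)$, with a uniformly random offset on the logarithmic scale.
2. Partition each window by Lemma 7, with $r=\Lambda a$ and $\omega=\varepsilon$.
3. For each part, use (H) to sample a hub tree of bounded depth, with error $\varepsilon a$ and failure probability $\varepsilon$.

In the *restricted problem*, a client either pays its penalty or connects through a common ancestor to an open facility in its own part. Both legs of the connection are rounded up to multiples of $\varepsilon a$. The restricted cost of a set of facilities is at least its cost with penalties.

We bound the restricted cost of an optimal solution. Let it serve client $j$ from facility $i$. If $d(i,j)\ge(1-\varepsilon)p(j)$, the penalty is at most $d(i,j)+\varepsilon p(j)$.

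Otherwise $\varepsilon p(j)\le p(i)\le2p(j)$ and $d(i,j)<p(j)$. With probability at least $1-3\varepsilon$, the points $i$ and $j$ lie in the same window and the same part, and are served by its hub tree. The client then pays at most $d(i,j)+3\varepsilon p(j)$. In the remaining case it pays at most $p(j)$. By (7), the expected restricted optimum is at most $(1+18\varepsilon)\mathrm{OPT}$.

**Solving the restricted problem.** The parts are independent, and each is solved exactly by dynamic programming on its hub tree. Label each node with the rounded distance to the nearest open facility in its subtree, or with $\infty$ if this exceeds $\Lambda a$. There are $O(\Lambda/\varepsilon)$ possible labels, and a client's payment is determined by the labels of its ancestors.

A state records the labels on the current path from the root, and which of them are already witnessed by an open facility. As the depth is bounded, the number of states per node depends only on $f$ and $\varepsilon$. This completes the proof of Theorem 2. ∎
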